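\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
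\newcommand{\fn}{\mathfrak n}
\newcommand{\fD}{\mathfrak D}
\newcommand{\hG}{\widehat G}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Local Langlands in families and the Plancherel measure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a quasi-split reductive $p$-adic group and let $\ell\neq p$ be any prime. A conjecture of Dat, Helm, Kurinczuk and Moss identifies the ring of invariant functions on Langlands parameters over $\overline\Z_\ell$ with the endomorphism ring of the Gelfand--Graev module.

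We show that a homomorphism between these rings, such as that of Fargues and Scholze, is an isomorphism provided that it is one over $\C$ and satisfies the Plancherel formula of Hiraga, Ichino and Ikeda. Both conditions involve only complex representations. As an application we obtain the conjecture at non-banal primes for $GSp_4$ and (if $\ell\neq2$) for unramified $SO_{2n}$, over unramified extensions of $\Q_p$ with $p>2$.

There are two ingredients, both valid for every $G$.
\begin{enumerate}
\item The ring of functions on parameters contains its own dual with respect to the conjectural Plancherel measure.
\item Endomorphisms of the Gelfand--Graev module have integral Plancherel traces.
\end{enumerate}
\end{abstract}

\tableofcontents

\section{Introduction}

Let $F$ be a non-Archimedean local field, with residue field of order $q$ and characteristic $p$. Let $G$ be the group of $F$-points of a connected quasi-split reductive group, and let $(U,\psi)$ be a Whittaker datum. Fix a prime $\ell\ne p$, put $\Lambda=\overline\Z_\ell$, and identify $\overline\Q_\ell$ with $\C$. Haar measures on $G$ will give open pro-$p$ subgroups volumes in $p^{\Z/2}\subset\Lambda^\times$.

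This paper compares two $\Lambda$-algebras. The first is
$$\cE=\End_G(\cW),\qquad \cW=\ind_U^G(\psi),$$
where the compact induction has coefficients in $\Lambda$. The second is
$$\cR=O(\cX)^{\hG},$$
where $\cX$ is the scheme of Langlands parameters over $\Lambda$. It is the product of rings $\cR_c$, indexed by the connected components of $\cX$. The $\C$-points of the $\cR_c$ are the classes of semisimple parameters.

The conjecture on the \emph{local Langlands correspondence in families} \cite{DHKM24} predicts that the correspondence comes from a homomorphism of $\cR$ to the Bernstein center over $\Lambda$, and that the resulting map $\cR\to\cE$ is an isomorphism. The homomorphism was constructed by Fargues and Scholze \cite{FS} when $\ell$ does not divide $|\pi_1(\hG)_{\rm tors}|$. Our subject is the isomorphism. It says that every congruence between parameters is matched by a congruence between generic representations.

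In order to state our result we recall the measure introduced in \cite{HII}.

\begin{defn}\label{def:HII}
Consider the classes of tempered parameters $\varphi:W_F\times SL_2(\C)\to{}^LG$. Let $S_\varphi$ be the centralizer of $\varphi$ in $\hG$. For $\varphi$ outside a lower-dimensional subset, $A=S_\varphi^\circ$ is a torus and the classes near $\varphi$ are its unramified twists by elements $a$ of the maximal compact subgroup of $A$. Define a measure there by
$$d\nu=\frac{|\gamma(0,\Lie\hG/\Lie A)|}{(1-q^{-1})^{\dim A}\,|\pi_0(S_\varphi)|}\,da .$$
Here $da$ is the Haar probability measure, the parameter acts by the adjoint representation, and the $\gamma$-factor is taken for an additive character of conductor $0$. For a function $f$ on semisimple parameters we write $\int f\,d\nu$ for $\int f(\varphi^{ss})\,d\nu(\varphi)$, where $\varphi^{ss}(w)=\varphi(w,\mathrm{diag}(|w|^{1/2},|w|^{-1/2}))$.
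\end{defn}

Let $\mu$ be the Plancherel measure of $G$, restricted to the $\psi$-generic tempered representations. For such a representation $\pi$ the space $\Hom_G(\cW,\pi)$ is a line, on which $z\in\cE$ acts by a scalar $z(\pi)$.

\begin{defn}\label{def:comp}
Let $L:\cR\to\cE$ be a homomorphism of $\Lambda$-algebras such that $\cW$ is the direct sum of the modules $\cW_c=L(1_c)\cW$. We call $L$ {\bf Plancherel compatible} if the following hold for every $c$.
\begin{enumerate}
\item[(H1)] $L$ induces an isomorphism $\cR_c\otimes\C\to\End_G(\cW_c\otimes\C)$.
\item[(H2)] $\int L(f)(\pi)\,d\mu(\pi)=\int f\,d\nu$ for all $f\in\cR_c$, up to a factor in $p^{\Z/2}$ that does not depend on $f$.
\end{enumerate}
\end{defn}

Condition (H1) is the correspondence between generic cuspidal data and semisimple parameters over $\C$. Condition (H2) follows if each tempered packet has a unique generic member, $L$ gives the semisimplification of its parameter, and its Plancherel density is the one predicted in \cite[Conjecture 1.5]{HII} (see also \cite{BP21}).

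\begin{introtheorem}[See \S\ref{sec:main}]\label{thm:A}
For every quasi-split $G$ and every $\ell\neq p$, a Plancherel compatible homomorphism $\cR\to\cE$ is an isomorphism.
\end{introtheorem}

Thus the isomorphism over $\Lambda$ needs no input from the modular representation theory of the particular group. Here are cases in which the hypotheses can be read off from the literature.

\begin{cor}[See Appendix \ref{app}]\label{cor:ex}
Assume that $p>2$ and that $F/\Q_p$ is unramified. The Fargues--Scholze map $\cR\to\cE$ is an isomorphism
\begin{enumerate}
\item for $G=GSp_4$ and all $\ell\neq p$;
\item for unramified $G=SO_{2n}$ and all $\ell\neq2,p$.
\end{enumerate}
More generally, (2) holds for any quasi-split $SO_{2n}$ over any $p$-adic field for which the Fargues--Scholze parameters are the semisimplifications of Arthur's, up to the outer automorphism.
\end{cor}

\begin{remark}
We do not prove (H1) or (H2) for general $G$. For such groups Theorem \ref{thm:A} reduces the conjecture to these two statements over $\C$, and is not an unconditional proof of it. Part (2) of the corollary uses \cite{Art} and inherits its hypotheses.
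\end{remark}

Theorem \ref{thm:A} is deduced from the next two theorems, which have no hypotheses.

\begin{introtheorem}[Duality; see \S\ref{sec:dual}]\label{thm:B}
Let $a\in\cR_c\otimes\C$. If $\int ab\,d\nu\in\Lambda$ for all $b\in\cR_c$, then $a\in\cR_c$.
\end{introtheorem}

\begin{introtheorem}[See \S\ref{sec:trace}]\label{thm:C}
If $z\in\cE$ vanishes on the summands of $\cW$ of sufficiently large depth, then $\int z(\pi)\,d\mu(\pi)\in\Lambda$.
\end{introtheorem}

Most of the paper is devoted to Theorem \ref{thm:B}.

\subsection{Related works}

\subsubsection{Projectivity and the Cohen--Macaulay property}
Our argument has a parallel in the work of Aizenbud, Bernstein and Sayag \cite{ABS}. They combine the projectivity of $\ind_U^G(\psi)$ with a Cohen--Macaulay property, in order to pass from a dense part of the spectrum of the Bernstein center to all of it. For us the dense part is the fibre of characteristic zero. Projectivity provides an integral trace. The counterpart of the Cohen--Macaulay property is duality for complete intersections, and it carries the isomorphism across $\ell$.

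\subsubsection{The correspondence in families}
Helm and Moss \cite{HM} proved the conjecture for $GL_n$, using a converse theorem. In \cite{DHKM24} it is proved for symplectic, unitary and odd orthogonal groups after inverting an integer, which leaves out the non-banal primes. Gamma factors and local transfer in families are studied in \cite{GK}. In depth zero there is a categorical approach \cite{Zhu}. We know of no earlier argument that applies to an arbitrary group, in arbitrary depth, at non-banal primes. Comparisons of the Fargues--Scholze map with other correspondences, which bear on our hypotheses, appear in \cite{Ham,Pen,DvHKZ,CF}.

\subsubsection{Sources of the method}
For finite reductive groups, the idea of identifying a Gelfand--Graev algebra by means of its symmetrizing form is used in \cite{BK,LS}. The computation in \S\ref{sec:meas} follows the method of Kazhdan and Okounkov \cite{KO}; the underlying residue calculus goes back to \cite{HO}. The functions built in \S\ref{ssec:basis} glue together Hall--Littlewood polynomials \cite{Mac}. Their construction is modelled on the quasi-exceptional sets of \cite{Bez} and on the decomposition by dominant weights in \cite{LNY}.

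\section{Parameters and twisted conjugacy classes}\label{sec:prel}

This section collects the known results that we need and fixes notation.

\subsection{The scheme of parameters}
We use a finite Galois form of ${}^LG$. Let $P_F\subset W_F$ be the wild inertia group. Choose lifts $\sigma,\Fr\in W_F$ of a generator of tame inertia and of the arithmetic Frobenius, with $\Fr\,\sigma\,\Fr^{-1}=\sigma^q$.

Let $P'\subset P_F$ be an open subgroup, normal in $W_F$ and acting trivially on $\hG$. The open and closed subscheme $\cX^{P'}\subset\cX$ classifies triples $(\varphi_0,y,x)$. Here $\varphi_0$ is an $L$-homomorphism on $P_F/P'$, the elements $y\in\hG\sigma$ and $x\in\hG\Fr$ act on $\varphi_0$ as $\sigma$ and $\Fr$ act on $P_F/P'$, and
$$xyx^{-1}=y^q .$$
Every connected component of $\cX$ lies in some $\cX^{P'}$.

\begin{theorem}[{\cite{DHKM25}, \cite[Chapter VIII]{FS}}]\label{thm:mod}
$ $
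\begin{enumerate}
\item $\cX^{P'}$ is affine, flat and finitely presented over $\Lambda$, with reduced generic fibre. The closed orbits in $\cX^{P'}(\C)$ consist of the semisimple parameters.
\item There are finitely many $\varphi_0$, defined over $\Lambda$, such that $\cX^{P'}=\bigsqcup\hG\times^{C}\cX_{\varphi_0}$. Here $C$ is the centralizer of $\varphi_0$, and $\cX_{\varphi_0}$ is the scheme of pairs $(y,x)$ completing $\varphi_0$.
\item $C$ is smooth, $C^\circ$ is split reductive, and $\pi_0(C)$ is a constant group of order prime to $\ell$. The scheme of those $y$ (resp. $x$) that act on $\varphi_0$ as prescribed is empty or a trivial $C$-torsor.
\end{enumerate}
\end{theorem}

\subsection{Twisted conjugacy}
If $\cF$ is a torsor under a complex reductive group $C$, we let $\avg_\cF$ be the $C$-invariant linear form on $O(\cF)$ with $\avg_\cF(1)=1$. It is the Haar integral over a compact form of $\cF$.

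\begin{theorem}[See \cite{Ste,Moh,Wen}]\label{thm:tw}
Let $H$ be a connected complex reductive group and $\theta$ an automorphism of finite order that preserves a pinning, with torus $T$ and Weyl group $W$. Put $T_\theta=T/(1-\theta)T$.
\begin{enumerate}
\item Semisimple elements of $H\theta$ are conjugate into $T\theta$, and $O(H\theta)^H=O(T_\theta)^{W^\theta}$. The points of this ring are the semisimple classes.
\item For $s\in T\theta$, the centralizer $H_s$ is reductive with maximal torus $(T^\theta)^\circ$. It is connected if $H$ is semisimple and simply connected.
\item The map $\xi\mapsto\exp(\xi)s$ identifies the formal neighborhood of $0$ in $\fh_s\git H_s$ with that of $s$ in $H\theta\git H$.
\item For a class function $f$ on $H\theta$, the number $\avg(f)$ is $|W^\theta|^{-1}$ times the constant term of $f\cdot\det(1-\Ad|\,\fh/\Lie T)$ on $T_\theta$.
\end{enumerate}
\end{theorem}

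\subsection{A linear form attached to a coset}\label{ssec:tau}
Let $\cF=Cx_0$ be a coset that normalizes a complex reductive group $C$, not necessarily connected. Assume that $\cF$ induces only finitely many outer automorphisms of $C^\circ$, each of finite order. Then $\cF$ preserves a non-degenerate symmetric form on $\fc=\Lie C$, so $\eta(x):=\det(-\Ad x|\fc)=\pm1$. For $f\in O(\cF)^C$ put
$$R_f(t)=\avg_\cF\frac{f(x)\,\eta(x)}{\det(1-t\Ad x|\fc)}\in\C[[t]].$$

Let $\cN\subset\fc$ be the nilpotent cone. By Kostant's theorem \cite{Kos}, $O(\fc)=O(\cN)\otimes O(\fc)^{C^\circ}$, the first factor has finite multiplicities, and the second is a polynomial ring. Hence $R_f$ is a rational function whose poles are roots of unity. We define
$$\tau_\cF(f)=q^{\dim\fc/2}\,R_f(q).$$

\section{Integrality of traces -- proof of Theorem \ref{thm:C}}\label{sec:trace}

We use the integral form of the projectivity theorem of \cite{ABS}.

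\begin{theorem}[See \cite{DHKM24}]\label{thm:proj}
The summands of $\cW$ of bounded depth are finitely generated projective objects in the category of smooth $\Lambda[G]$-modules.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Regard $z$ as an endomorphism of a summand $\cW'$ of bounded depth. By Theorem \ref{thm:proj}, $\cW'$ is a direct summand of $\Pi=\ind_J^G(\Lambda)^m$, for some $m$ and some open pro-$p$ subgroup $J$. Extend $z$ by zero to $\Pi$. As the volume of $J$ is a unit, $z$ is given by a matrix $(z_{ij})$ of $\Lambda$-valued functions in the Hecke algebra of $(G,J)$. The Plancherel formula \cite{Wal} expresses $\sum_iz_{ii}(1)\in\Lambda$ as the integral, over all tempered $\pi$, of
$$\tr\big(z\,|\Hom_G(\Pi,\pi)\big)=\tr\big(z\,|\Hom_G(\cW',\pi)\big).$$
Now $\Hom_G(\cW,\pi)$ is the space of $\psi^{-1}$-Whittaker functionals on $\tilde\pi\cong\bar\pi$. It is a line if $\pi$ is $\psi$-generic and zero otherwise. So the integral is $\int z\,d\mu$.
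\end{proof}

\section{An algebraic formula for the measure $\nu$}\label{sec:meas}

Let $\iota$ run over the classes of restrictions to inertia of semisimple parameters. The possible images of $\Fr$ in an extension of $\iota$ form a coset $\cF_\iota$ of the centralizer $C_\iota$. Put
$$\cA=\bigoplus_\iota O(\cF_\iota)^{C_\iota},\qquad \tau=\sum_\iota q^{(\dim\hG+\Sw(\iota))/2}\,\tau_{\cF_\iota},$$
where $\Sw(\iota)$ is the Swan conductor of $\Ad\circ\iota$. By Theorem \ref{thm:mod}(1), restriction gives embeddings $\cR_c\subset\cR_c\otimes\C\subset\cA$.

\begin{prop}\label{prop:meas}
For $f\in\cA$ we have $\int f\,d\nu=\tau(f)$.
\end{prop}

\begin{proof}
Fix $\iota$ and drop it from the notation.

\emph{Step 1. Expansion at $t=\infty$.} By linearity, we may assume that $g=f\eta$ is the character of a representation $V$ of the reductive group generated by $\cF$. For a graded representation $E$ of this group, put
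$$[E]=\sum_nt^n\tr\big(x\,|(V\otimes E_n)^C\big),\qquad x\in\cF .$$
Then $R_f=[O(\fc)]$. By Kostant's theorem, the local cohomology $H^*_\cN(\fc,O)$ is the tensor product of $O(\cN)$ with the local cohomology of the affine space $\fc\git C^\circ$ at the origin. Therefore $\sum(-1)^i[H^i_\cN(\fc,O)]$ is the Laurent expansion of $R_f$ at $t=\infty$.

\emph{Step 2. Nilpotent orbits.} Stratify $\cN$ by $C$-orbits. Only the $\cF$-stable orbits contribute to the trace. For such an orbit, choose a homomorphism $SL_2\to C$ whose nilpotent element $e$ lies in it, and let $h$ be the corresponding cocharacter. Let $Z_e\subset C$ and $\cF_e\subset\cF$ be the centralizers of this $SL_2$. Then $\cF_e$ is a coset of $Z_e$. Write
$$\fc=\bigoplus_{j\ge0}E_j\otimes\Sym^j\C^2 .$$
Under $\cF_e$, the space $E_j$ is orthogonal for even $j$ and symplectic for odd $j$.

The centralizer of $e$ is $Z_e\ltimes U_e$, with $\Lie U_e\cong\bigoplus_{j>0}E_j$. The normal space to the orbit at $e$ is $N\cong\bigoplus_{j\geq0}E_j$. The local cohomology along the orbit is filtered by the cohomology of the homogeneous bundles $\Sym^mN\otimes\det N$, shifted by $\dim N$. By Frobenius reciprocity, its $V$-multiplicity is obtained by taking the cohomology of $\Lie U_e$ and then the $Z_e$-invariants.

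The grading is computed by the composition of $h(t^{1/2})$ with dilation by $t^{-1}$, which fixes $e$. This acts by $t^{-1-j/2}$ on the $j$-th summand of $N$, and by $t^{-j/2}$ on the $j$-th summand of $(\Lie U_e)^*$. So the orbit contributes the expansion in $t^{-1/2}$ of
\begin{equation}\label{eq:orb}
\avg_{k\in\cF_e}\ g\big(k\,h(t^{1/2})\big)\,
\frac{\prod_{j>0}\det(1-t^{-j/2}k|E_j)}{\prod_{j\ge0}\det(1-t^{1+j/2}k|E_j)} .
\end{equation}
On a compact form of $\cF_e$ the expansion converges uniformly for $t=q$. Hence $R_f(q)$ is the sum of the integrals \eqref{eq:orb} at $t=q$.

\emph{Step 3. Comparison with $\gamma$-factors.} The pairs $(e,k)$, with $k$ in the compact form, give the tempered parameters $\varphi$ that extend $\iota$. The element $k\,h(q^{1/2})$ is conjugate to $\varphi^{ss}(\Fr)$. Put $d=\sum\dim E_j$. Then
$$L(s,\Ad\varphi)=\prod_{j\geq0}\det(1-q^{-s-j/2}k|E_j)^{-1},\qquad |\varepsilon(0,\Ad\varphi)|=q^{(\Sw(\iota)+\dim\hG-d)/2}.$$
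The parities of the $E_j$ give $\prod_j\det(-k|E_j)=\eta(k)$. So at $t=q$ the denominator in \eqref{eq:orb} equals
$$\eta(k)\,q^{(\dim\fc+d)/2}L(1,\Ad\varphi)^{-1}.$$
The contribution of the orbit to $\tau(f)$ is therefore
$$\avg_{k\in\cF_e}\ f(\varphi^{ss})\,|\varepsilon(0,\Ad\varphi)|\,L(1,\Ad\varphi)\prod_{j>0}\det(1-q^{-j/2}k|E_j).$$
By Weyl's integration formula, the Haar probability measure on the compact form of $\cF_e$ induces on conjugacy classes the density
$$|\det(1-k|E_0/\Lie A)|\,|\pi_0(S_\varphi)|^{-1}\,da .$$
The product of these factors is the density in Definition \ref{def:HII}.
\end{proof}

\section{Duality -- proof of Theorem \ref{thm:B}}\label{sec:dual}

\subsection{Outline}
There are four steps.
\begin{enumerate}
\item We remove wild inertia, and then enlarge the center so that the weight lattice has a Galois-stable basis (\S\S\ref{ssec:tame}--\ref{ssec:good}).
\item To each Levi subgroup $M$ we attach a finite complete intersection $\cB_M$, with a perfect trace form (\S\ref{ssec:fin}).
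\item For each dominant weight $\lambda$ we construct two families of integral functions on parameters, indexed by $\cB_{M_\lambda}$. They are traces on perfect complexes (\S\ref{ssec:basis}).
\item On a dense set of parameters these functions are Hall--Littlewood polynomials. This shows that the two families span lattices that are dual under $\tau$ (\S\ref{ssec:end}).
\end{enumerate}

\subsection{Tame data}\label{ssec:tame}

\begin{defn}
A {\bf tame datum} $\fD=(H,\theta,\vartheta,z)$ consists of a pinned connected split reductive group $H$ over $\Lambda$, a central element $z\in H(\Lambda)$, and pinned automorphisms $\theta,\vartheta$ that generate a finite group and satisfy $\vartheta\theta\vartheta^{-1}=\theta^q$.
\end{defn}

Given $\fD$, let $\sigma$ and $\Fr$ be symbols that act on $H$ by $\theta$ and $\vartheta$, with $\Fr\,\sigma\,\Fr^{-1}=z\sigma^q$. Put
$$\cX(\fD)=\{(y,x)\in H\sigma\times H\Fr:\ xyx^{-1}=y^q\},\qquad\cR(\fD)=O(\cX(\fD))^H.$$
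For semisimple $s\in H(\C)\sigma$, let $\cF_s=\{x:xsx^{-1}=s^q\}$. If it is not empty, it is a coset of $H_s$. It normalizes $H_s$, because $H_{s^q}$ contains $H_s$ and is isomorphic to it. Summing over the classes of such $s$, put
$$\cA(\fD)=\bigoplus_sO(\cF_s)^{H_s},\qquad\tau_\fD=\sum_s\tau_{\cF_s}.$$
There are finitely many classes, as will be clear from \S\S\ref{ssec:good}--\ref{ssec:fin}.

\begin{prop}\label{prop:tame}
If $a\in\cA(\fD)$ satisfies $\tau_\fD(a\cdot\cR(\fD))\subset\Lambda$, then $a$ lies in the image of $\cR(\fD)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:B}, given Proposition \ref{prop:tame}]
Take the $\varphi_0$ and $C$ of Theorem \ref{thm:mod} that correspond to the component $c$, and put $H=C^\circ$. Split $\cX_{\varphi_0}$ according to the $H$-cosets of $y$ and $x$. The map $H(\Lambda)\to H_{\rm ad}(\Lambda)$ is onto, so each coset contains an element that preserves a fixed pinning. Also $H$ has finite index in the normalizer of $\varphi_0(P_F)$. Hence $\cX_{\varphi_0}=\bigsqcup_i\cX(\fD_i)$ for finitely many tame data, and
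$$O(\cX_{\varphi_0})^C=\Big(\prod_i\cR(\fD_i)\Big)^{\pi_0(C)}.$$

The $C$-class of a semisimple $s$ consists of $|\pi_0(C)|/[C_s:H_s]$ classes under $H$. The corresponding coset $\cF_\iota$ consists of $[C_s:H_s]$ cosets of $H_s$. The Swan conductor depends only on $\varphi_0$. So on invariant functions $\tau$ equals $|\pi_0(C)|^{-1}\sum_i\tau_{\fD_i}$, up to a power of $q^{1/2}$.

Let $a$ be as in the theorem. We can average over $\pi_0(C)$, whose order is a unit. By Proposition \ref{prop:meas}, it follows that $a$ pairs integrally with each $\cR(\fD_i)$. So $a$ is the image of an element of $\prod_i\cR(\fD_i)$. The average of that element is invariant and has the same image.
\end{proof}

\subsection{Good data}\label{ssec:good}
Let $T$ be the torus of the pinning, $W$ its Weyl group, and $X=X^*(T)$.

\begin{defn}
The datum $\fD$ is {\bf good} if $X$ has a basis, stable under $\theta$ and $\vartheta$, that consists of weights $\omega_\alpha$ dual to the simple coroots and of characters of $H$.
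\end{defn}

\begin{lemma}\label{lem:good}
It is enough to prove Proposition \ref{prop:tame} for good data.
\end{lemma}

\begin{proof}
Embed $X$, with torsion-free cokernel, in a permutation lattice $X_0$ for $\langle\theta,\vartheta\rangle$; the coinduced module will do. Let $X_1$ be the weight lattice of the root system, and embed $X$ diagonally in $\tilde X=X_1\oplus X_0$. Use the roots of $H$, and let the coroots factor through $X_1$. This root datum defines a central extension $\tilde H\to H$ by a torus $S$. Lifting $z$, we get a good datum $\tilde\fD$.

For $(y,x)\in\cX(\fD)$, the defect $\tilde x\tilde y\tilde x^{-1}\tilde y^{-q}$ of a pair of lifts lies in $S$. A change of lifts alters it by a homomorphism $\partial:S\times S\to S$. The image of $\partial$ contains $(1-\theta)S$, and on $S_\theta$ it induces the isogeny $\vartheta-q$, of degree $m$, say. So $\partial$ is faithfully flat, and $\cX(\tilde\fD)\to\cX(\fD)$ is a torsor under the diagonalizable group $D=\ker\partial$. Thus $\cR(\tilde\fD)$ is graded by $X^*(D)$, with $\cR(\fD)$ in degree zero. The form $\tau_{\tilde\fD}$ is $D(\C)$-invariant, so it vanishes in the other degrees.

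We claim that $\tau_{\tilde\fD}$ restricts to $\tau_\fD$ on $\cA(\fD)$, up to a power of $q^{1/2}$. Fix $s$, and let $\Sigma$ be the $S_\theta$-torsor of lifts of $s$ modulo $S$-conjugacy. The group $H_s$ acts on $\Sigma$ through a homomorphism to $S_\theta$. Its kernel $H_s'$ is the image of $\tilde H_{\tilde s}$, for any lift $\tilde s$, and has finite index $n$.

Each $x\in\cF_s$ lifts to $\cF_{\tilde s}$ for exactly $m$ elements $\tilde s\in\Sigma$. For a given $\tilde s$, the elements $x$ that lift form a coset of $H_s'$ or the empty set. Each $\tilde H$-class over $s$ meets $\Sigma$ in $n$ points. Hence the sum of $\avg_{\cF_{\tilde s}}$ over these classes is $m\avg_{\cF_s}$ on class functions of $\cF_s$. On the other hand, $\tilde\fh_{\tilde s}$ is an extension of $\fh_s$ by $V=(\Lie S)^\theta$. This multiplies the integrand that defines $\tau$ by
$$q^{\dim V/2}\,\frac{\det(-\vartheta|V)}{\det(1-q\vartheta|V)}=\frac{q^{\dim V/2}}m .$$
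The claim follows.

Consequently, if $a$ pairs integrally with $\cR(\fD)$, then it pairs integrally with $\cR(\tilde\fD)$. It is then the image of an element of $\cR(\tilde\fD)$, and hence of the part of degree zero of that element.
\end{proof}

From now on $\fD$ is good. Then $T^\theta$ is a torus. Let $r$ be its dimension. Its character lattice $X_\theta$ has a basis indexed by the $\theta$-orbits on the basis of $X$.

The centralizer $H_s$ of a semisimple $s\in T(\C)\sigma$ is connected. Indeed, $H_{\rm der}$ is simply connected, so $H_s\cap H_{\rm der}$ is connected by Theorem \ref{thm:tw}(2). Moreover, $T^\theta$ maps onto $(H/H_{\rm der})^\theta$.

\subsection{Finite complete intersections}\label{ssec:fin}
Let $M\subset H$ be a standard Levi subgroup that is stable under $\theta$ and $\vartheta$. It defines a good datum too. Put
$$\Theta_M=\Spec\Lambda[X^\theta]^{W_M^\theta}.$$
Consider the traces of $M\sigma$ on those Weyl modules of $M$ whose highest weights are the $\theta$-orbit sums of basis elements. On $T\sigma$ they have the highest weights as leading terms. By triangularity, they are coordinates that identify $\Theta_M$ with $\mathbb A^{r'}\times\mathbb G_m^{r-r'}$ for some $r'$. In particular, functions on $\Theta_M$ extend to invariant functions on $M\sigma$ over $\Lambda$.

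The map
$$\rho(y)=\Fr^{-1}y^q\,\Fr$$
preserves $M\sigma$. On $T_\theta$ it is a translate of $q\vartheta^{-1}$, and it induces a map $\rho_M$ of $\Theta_M$. Let $\cB_M$ be the ring of functions on the scheme of fixed points of $\rho_M$. Its $\C$-points are the semisimple classes $s$ in $M\sigma$ for which $\cF_s$ meets $M\Fr$.

\begin{lemma}\label{lem:fin}
$ $
\begin{enumerate}
\item Let $s$ be a point of $\cB_M$, let $\fl=\Lie M_s$, and let $x$ range over $\cF_s\cap M\Fr$. Then
$$\Big[\avg\det(1-t\Ad x|\fl)^{-1}\Big]_{t=q}=\det(1-d_s\rho_M)^{-1}$$
and
$$\det(-d_s\rho_M)=q^{(r+\dim\fl)/2}\det(-\Ad x|\fl).$$
\item $\cB_M$ is finite and free over $\Lambda$, with reduced generic fibre. The following pairing on it is perfect:
$$(h,h')\mapsto\sum_s\frac{h(s)h'(s)}{\det(1-d_s\rho_M)} .$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Theorem \ref{thm:tw}(3), near $s$ the map $\rho_M$ is the map induced by $q\Ad(x)^{-1}$ on $\fl\git M_s$. Choose homogeneous generators of $O(\fl)^{M_s}$ that are eigenvectors for it. Their eigenvalues are $\epsilon_iq^{d_i}$, where $d_i$ are the degrees and $\epsilon_i$ are roots of unity. The average in question is the graded trace of $x$ on the invariants, which is $\prod(1-\epsilon_it^{d_i})^{-1}$. This gives the first formula.

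For the second, we have $\sum d_i=(r+\dim\fl)/2$. Take $x$ to preserve a Borel pair of $M_s$. It fixes the product of the positive roots, which is the Jacobian of the generators. Hence $\prod(-\epsilon_i)$ is the determinant of $-x$ on the Cartan subalgebra, and this equals $\det(-\Ad x|\fl)$.

(2) The preimage of $\Spec\cB_M$ in $T_\theta$ is supported on the union of the schemes $\{\rho(t)=wt\}$, for $w\in W_M^\theta$. These are finite over $\Lambda$, since $q\vartheta^{-1}-w$ is an isogeny. So $\cB_M$ is finite. It is cut out by the $r$ equations $u_i-\rho_M^*u_i$, where $u_i$ are the coordinates on $\Theta_M$. It is therefore a flat complete intersection, with Jacobian $J=\det(1-d\rho_M)$. By (1), $J$ does not vanish on the generic fibre.

By Tate's theorem \cite[Appendix]{MR}, the $\cB_M$-module $\Hom_\Lambda(\cB_M,\Lambda)$ has a free generator $\mathrm{Res}$ such that $\mathrm{Res}(Jh)$ is the trace of $h$. That is, $\mathrm{Res}(h)=\sum h(s)/J(s)$.
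\end{proof}

\subsection{Integral functions on parameters}\label{ssec:basis}
An element $\lambda\in X_\theta$ is dominant if its coefficients at the orbits of the $\omega_\alpha$ are non-negative. Let $X^+$ be the set of dominant elements fixed by $\vartheta$. For $\lambda\in X^+$, let $M=M_\lambda$ be the standard Levi subgroup given by the simple roots whose coefficients vanish. The stabilizer of $\lambda$ in $W^\theta$ is $W_M^\theta$. Let $P^+$ be the standard parabolic subgroup with Levi factor $M$, and $P^-$ its opposite.

Lift $\lambda$ to $\tilde\lambda\in X^*(M)$. Since $X^*(M)$ is spanned by a stable subset of the basis, there is $\xi\in X^*(M)$ with
\begin{equation}\label{eq:xi}
\tilde\lambda-\tilde\lambda\circ\vartheta^{-1}=\xi-\xi\circ\theta .
\end{equation}
Then $\chi_\lambda(a\sigma,b\Fr)=\xi(a)\tilde\lambda(\vartheta^{-1}b)$ is an invertible $M$-invariant function on $M\sigma\times M\Fr$.

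Suppose that $s$ and $x$ normalize a conjugate $Q$ of $P^\pm$. Conjugating $Q$ back and projecting to $M$ gives a pair $(s_Q,x_Q)$, well defined up to $M$-conjugacy. Let $\fn_Q$ be the nilradical of $\Lie Q$.

\begin{prop}\label{prop:e}
For $h\in O(\Theta_M)$ there are elements $e^\pm_{\lambda,h}\in\cR(\fD)$ with the following property. For semisimple $s$ and for $x$ in a dense open subset of $\cF_s$,
\begin{equation}\label{eq:e}
e^\pm_{\lambda,h}(s,x)=\sum_Q h(s_Q)\,\chi_\lambda(s_Q,x_Q)^{\pm1}\,\frac{\det(1-q\Ad x|\fn_Q\cap\fh_s)}{\det(1-\Ad x|\fn_Q\cap\fh_s)} ,
\end{equation}
where $Q$ runs over the conjugates of $P^\mp$ that are normalized by $s$ and $x$.
\end{prop}

\begin{proof}
We treat the upper sign. For the lower sign, replace $P^-,\tilde\lambda,\xi$ by $P^+,-\tilde\lambda,-\xi$. Put $P=P^-$ and $\cP=H/P$.

\emph{Construction.} Consider
$$\beta:[P\sigma/P]\to[H\sigma/H].$$
Over $H\sigma$ it is the projection from the scheme of pairs $(y,Q)\in H\sigma\times\cP$ with $yQy^{-1}=Q$. That scheme is the preimage of the diagonal under a smooth map to $\cP\times\cP$. So $\beta$ is a projective local complete intersection morphism.

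Let $\cL$ be the line bundle on $[P\sigma/P]$ given by $\tilde\lambda$. Then $\cK=R\beta_*\cL$ is a perfect complex, compatible with derived base change, and $O(\Theta_M)$ acts on it. The map $\rho$, together with $\vartheta^{-1}$ on the groups, acts on both stacks and commutes with $\beta$. By \eqref{eq:xi}, the function $\xi$ gives an isomorphism $\rho^*\cL\cong\cL$. We obtain a morphism $\rho^*\cK\to\cK$.

At a point $(y,x)$ of $\cX(\fD)$, the element $x$ gives an isomorphism $y\to\rho(y)$ in $[H\sigma/H]$. So the pullback of $\cK$ to $[\cX(\fD)/H]$ has an endomorphism $\Phi:\cK\cong\rho^*\cK\to\cK$. Define $e^+_{\lambda,h}=\tr(h\circ\Phi)\in\cR(\fD)$.

\emph{Values.} Traces commute with base change, so we may compute on the derived fibre at $(s,x)$. This is the cohomology of $\cL$ on the derived intersection of the graph of $s$ with the diagonal of $\cP$. As $s$ is semisimple, the intersection is clean. It is supported on the smooth variety $\cP^s$, and its Tor sheaves are $\Omega^i_{\cP^s}$.

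The element $x$ maps $\cP^s$ isomorphically onto $\cP^{s^q}\supset\cP^s$, so it preserves $\cP^s$. The map $\Phi$ is translation by $x$, followed by restriction from the derived fixed locus of $s^q$ to that of $s$. For a local coordinate $u$ we have
$$(y^q)^*u-u=\sum_{j=0}^{q-1}(y^j)^*(y^*u-u).$$
So the restriction acts by $q$ on the first Tor sheaf, and by $q^i$ on $\Omega^i_{\cP^s}$. The function $h$ acts on these sheaves through the locally constant function $h(s_Q)$. Therefore
$$e^+_{\lambda,h}(s,x)=\sum_i(-q)^i\tr\big(hx\,\big|\,R\Gamma(\cP^s,\Omega^i\otimes\cL)\big).$$

The components of $\cP^s$ are partial flag varieties of $H_s$, with cotangent space $\fn_Q\cap\fh_s$ at $Q$. For generic $x$ the fixed points are isolated and non-degenerate. At a fixed point, $x$ acts on the fibre of $\cL$ by $\chi_\lambda(s_Q,x_Q)$. The Atiyah--Bott fixed point formula now gives \eqref{eq:e}.
\end{proof}

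In \eqref{eq:e}, each $s_Q$ is a point of $\cB_M$. So the image of $e^\pm_{\lambda,h}$ in $\cA(\fD)$ depends only on the image of $h$ in $\cB_M$. We extend the notation linearly to $h\in\cB_M\otimes\C$.

\subsection{Proof of Proposition \ref{prop:tame}}\label{ssec:end}
We first state a fact about a single coset. Let $C$ be a connected complex reductive group and $\cF=Cx_0$, where $x_0$ acts by a pinned automorphism of finite order. Let $\kappa$ be a dominant weight fixed by $x_0$. Let $C_\kappa$ be its Levi subgroup, and $\fn^\pm$ the nilradicals of the standard and opposite parabolics. Write $W'$ for the $x_0$-fixed part of the Weyl group of $C$, and $W'_\kappa$ for the stabilizer of $\kappa$ in it. On the coset of the maximal torus, define
$$\mathsf H^\pm_\kappa(t)=\sum_{w\in W'/W'_\kappa}w\Big(e^{\pm\kappa}\,\frac{\det(1-t\Ad x|\fn^\mp)}{\det(1-\Ad x|\fn^\mp)}\Big).$$

\begin{lemma}\label{lem:HL}
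The $\mathsf H^\pm_\kappa(t)$ are regular class functions on $\cF$, polynomial in $t$. For each value of $t$, the $\mathsf H^+_\kappa(t)$ form a basis of $O(\cF)^C$. Moreover,
$$\avg_\cF\frac{\mathsf H^+_\kappa(t)\,\mathsf H^-_{\kappa'}(t)}{\det(1-t\Ad x|\fc)}=\delta_{\kappa\kappa'}\,\avg_{C_\kappa x_0}\frac1{\det(1-t\Ad x|\Lie C_\kappa)} .$$
\end{lemma}

This is the orthogonality of Hall--Littlewood polynomials. We prove it in this form in \S\ref{ssec:HL}.

Let $\lambda\in X^+$ and $M=M_\lambda$. Represent a point of $\cB_M$ by $s\in T(\C)\sigma$, and let $\delta_s\in\cB_M\otimes\C$ be its characteristic function. A semisimple element of $P^\pm\sigma$ is conjugate under $P^\pm$ to its projection to $M\sigma$. So the $Q$ for which $s_Q$ is $M$-conjugate to $s$ form a single $H_s$-orbit, namely $H_s/(H_s\cap P^\pm)$.

Choose a pinning of $H_s$ with torus $T^\theta$ for which $H_s\cap P^+$ is standard. Choose $x_0\in\cF_s\cap M\Fr$ preserving it. Then $\lambda$ is a dominant weight $\kappa$ of $H_s$, fixed by $x_0$, with Levi subgroup $M_s$. By \eqref{eq:e}, the function $e^\pm_{\lambda,\delta_s}$ is supported on the summand $s$ of $\cA(\fD)$. There it equals
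\begin{equation}\label{eq:eH}
\chi_\lambda(s,x_0)^{\pm1}\,\mathsf H^\pm_\kappa(q).
\end{equation}

Every pair consisting of a summand $s$ of $\cA(\fD)$ and a weight $\kappa$ as in Lemma \ref{lem:HL} arises exactly once in this way. Indeed, both kinds of pairs index the orbits in $(T_\theta(\C)\times X_\theta)/W^\theta$ that are fixed by $\rho\times\vartheta^{-1}$. Projecting first to $X_\theta/W^\theta$ gives the pairs ($\lambda$, point of $\cB_{M_\lambda}$). Projecting first to $T_\theta(\C)/W^\theta$ gives the pairs $(s,\kappa)$, because the stabilizer of $s$ is the Weyl group of the connected group $H_s$.

By Lemma \ref{lem:HL}, any $a\in\cA(\fD)$ is therefore a finite sum
$$a=\sum_\lambda e^+_{\lambda,h_\lambda},\qquad h_\lambda\in\cB_{M_\lambda}\otimes\C .$$
Combining \eqref{eq:eH} with Lemmas \ref{lem:HL} and \ref{lem:fin}(1), we get for $h'\in\cB_M$
$$\tau_\fD\big(a\cdot e^-_{\lambda,h'}\big)=\sum_{s\in\cB_M(\C)}\frac{u(s)\,h_\lambda(s)\,h'(s)}{\det(1-d_s\rho_M)},\qquad u(s)=q^{\dim\fh_s/2}\det(-\Ad x_0|\fh_s).$$

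By Lemma \ref{lem:fin}(1) for the group $H$, the function $u$ is the pullback of $q^{-r/2}\det(-d\rho_H)\in\cB_H$ along $\Theta_M\to\Theta_H$. So $u\in\cB_M$. Its values are units and $\cB_M$ is finite over $\Lambda$, so $u\in\cB_M^\times$.

If $a$ pairs integrally with $\cR(\fD)$, Lemma \ref{lem:fin}(2) now gives $h_\lambda\in\cB_{M_\lambda}$ for all $\lambda$. By Proposition \ref{prop:e}, $a$ lies in the image of $\cR(\fD)$. \qed

\begin{remark}
Take $H=SL_2$ with $\theta,\vartheta,z$ trivial, and identify $X^+$ with $\Z_{\ge0}$. Then $\tr x=e^+_{1,1}$ and $(\tr x)^2=e^+_{2,1}+e^+_{0,h}$. The function $h$ takes the value $q+1$ at central $s$. At other $s$ it is $2$ if $s^q=s$, and $0$ if $s^q=s^{-1}$. This is the character of $SL_2(\mathbb F_q)$ on the projective line.
\end{remark}

\subsection{Proof of Lemma \ref{lem:HL}}\label{ssec:HL}
By the Atiyah--Bott formula, $\mathsf H^\pm_\kappa(t)$ is the sum of $(-t)^i$ times the trace of $x$ on the cohomology of $\Omega^i$, twisted by a line bundle, over a flag variety. So it is a regular class function, polynomial in $t$.

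Each ratio of determinants is a product of factors $(1-\epsilon t^ke^\beta)/(1-\epsilon e^\beta)$, where $\epsilon=\pm1$ and $\beta$ is the sum of an $x_0$-orbit of roots. Expand all of them in the negative direction. We see that the exponents of $\mathsf H_\kappa^+$ are at most $\kappa$, and that $e^\kappa$ has coefficient $1$. With Theorem \ref{thm:tw}(1), this gives the basis property. By $W'$-invariance, the exponents of $\mathsf H^\pm_\kappa$ lie in the convex hull of $\pm W'\kappa$.

Fix an inner product on the weights that is invariant under the Weyl group and $x_0$. The two signs play symmetric roles, so we may assume that $|\kappa'|\le|\kappa|$. Apply Theorem \ref{thm:tw}(4) to $C$, unfold the sum defining $\mathsf H_\kappa^+$, and apply Theorem \ref{thm:tw}(4) to $C_\kappa$. The left side of the asserted identity becomes
$$\avg_{C_\kappa x_0}\ e^\kappa\,\mathsf H^-_{\kappa'}(t)\cdot\frac{\det(1-\Ad x|\fn^+)}{\det(1-t\Ad x|\fn^+)}\cdot\frac1{\det(1-t\Ad x|\Lie C_\kappa)} .$$

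Grade the exponents by their inner product with $\kappa$. Only degree zero survives the average. The last factor has degree zero. The middle factor is $1$ plus terms of positive degree. The exponents of $e^\kappa\mathsf H^-_{\kappa'}$ have degree at least $|\kappa|^2-|\kappa||\kappa'|\ge0$. Degree zero can occur only for the exponent $-\kappa$ of $\mathsf H^-_{\kappa'}$. This exponent is present only if $\kappa'=\kappa$, and its coefficient is then $1$. \qed

\section{The isomorphism -- proof of Theorem \ref{thm:A}}\label{sec:main}

By \cite{BH}, $\End_G(\cW\otimes\C)$ is the product of those factors of the complex Bernstein center that correspond to generic cuspidal data. In particular $\cE$ is commutative, and so it is the product of the rings $\cE_c=\End_G(\cW_c)$. By (H1), $\cW_c\otimes\C$ involves only finitely many Bernstein components. Hence $\cW_c$ has bounded depth.

The map $\cR_c\to\cE_c$ is injective, by (H1) and the flatness of $\cR_c$. Let $z\in\cE_c$. By (H1) we have $z=L(a)$ for some $a\in\cR_c\otimes\C$. For $b\in\cR_c$, the element $zL(b)$ lies in $\cE_c$. So (H2) and Theorem \ref{thm:C} give
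$$\int ab\,d\nu\in\Lambda^\times\cdot\int\big(zL(b)\big)(\pi)\,d\mu(\pi)\subset\Lambda .$$
By Theorem \ref{thm:B}, $a\in\cR_c$. \qed

\appendix
\section{The groups $GSp_4$ and $SO_{2n}$}\label{app}

Here we deduce Corollary \ref{cor:ex}. For the primes in question $\ell\nmid|\pi_1(\hG)_{\rm tors}|$, so the Fargues--Scholze map $L$ is defined over $\Lambda$. It is compatible with parabolic induction, twisting by characters and isomorphisms of groups \cite[Theorem I.9.6]{FS}.

\begin{lemma}\label{lem:crit}
Suppose that for each Levi subgroup $M$ of $G$, including $G$ itself, there is a bijection $\pi\mapsto\varphi_\pi$ from generic essentially square-integrable representations to discrete parameters, such that:
\begin{enumerate}
\item[(a)] the Fargues--Scholze parameter of $\pi$ is $\varphi_\pi^{ss}$;
\item[(b)] $\pi$ is supercuspidal if and only if $\varphi_\pi$ is trivial on $SL_2$;
\item[(c)] the formal degree of $\pi$ is given by \cite[Conjecture 1.4]{HII}, and its Harish-Chandra $\mu$-function in $G$ is given by the $\gamma$-factor of $\varphi_\pi$ on $\Lie\hG/\Lie\widehat M$.
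\end{enumerate}
Then $L$ is Plancherel compatible.
\end{lemma}

\begin{proof}
Representatives of Weyl group elements can be chosen to respect genericity \cite{Sha}. So, by (a), the bijections commute with the relative Weyl groups and with unramified twists.

By (b), they identify generic cuspidal data with semisimple parameters, as families of torus orbits modulo Weyl groups. These quotients are the spectra of the two rings in (H1), by \cite{BH} and \cite{DHKM25}. This proves (H1).

In the same way, the bijections identify the families of generic tempered representations in the Plancherel formula with the families of tempered parameters. Under (c) the Plancherel density of such a family is the one in Definition \ref{def:HII}; see \cite[\S1]{HII} and \cite{BP21}. This proves (H2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ex}]
For general linear factors of Levi subgroups, the conditions of Lemma \ref{lem:crit} are known \cite{FS,HII}.

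For $GSp_4$, the bijection and (b) are in \cite{GT}, and (a) is the theorem of \cite{Ham}. The formal degrees are computed in \cite{GI}. The proper Levi subgroups are products of general linear groups, and the $\mu$-functions are computed in \cite{Sha}.

For even orthogonal groups, \cite{Art} and \cite{Ato} give the bijection modulo the pinned outer automorphism $\varsigma$. Moreover, $\pi^\varsigma\cong\pi$ exactly when its parameter is fixed by $\varsigma$ \cite[\S8.4]{Art}. By \cite{Pen}, (a) holds modulo $\varsigma$ when $p>2$ and both $F$ and the group are unramified. In the last assertion of the corollary, this is the assumption.

A discrete parameter is determined by its semisimplification. So we can define $\varphi_\pi$ as the member of its $\varsigma$-orbit for which (a) holds. This is a bijection, because $L$ commutes with $\varsigma$. Conditions (b) and (c) are insensitive to $\varsigma$. Condition (b) follows from M{\oe}glin's classification (see \cite{Xu}). The formal degrees are given by \cite{BP25}, and the $\mu$-functions by \cite[\S2.3]{Art}.

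In both cases Lemma \ref{lem:crit} and Theorem \ref{thm:A} apply.
\end{proof}

\begin{thebibliography}{DHKM25}

\bibitem[ABS]{ABS} A. Aizenbud, J. Bernstein and E. Sayag, \emph{Strong density of spherical characters attached to unipotent subgroups}, arXiv preprint, 2022.

\bibitem[Art]{Art} J. Arthur, \emph{The endoscopic classification of representations}, AMS Colloquium Publications 61, 2013.

\bibitem[Ato]{Ato} H. Atobe, \emph{On the uniqueness of generic representations in an $L$-packet}, Int. Math. Res. Not. (2017).

\bibitem[Bez]{Bez} R. Bezrukavnikov, \emph{Quasi-exceptional sets and equivariant coherent sheaves on the nilpotent cone}, Represent. Theory 7 (2003).

\bibitem[BH]{BH} C. Bushnell and G. Henniart, \emph{Generalized Whittaker models and the Bernstein center}, Amer. J. Math. 125 (2003).

\bibitem[BK]{BK} C. Bonnaf\'e and R. Kessar, \emph{On the endomorphism algebras of modular Gelfand--Graev representations}, J. Algebra 320 (2008).

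\bibitem[BP21]{BP21} R. Beuzart-Plessis, \emph{Plancherel formula for $GL_n(F)\backslash GL_n(E)$ and applications to the Ichino--Ikeda and formal degree conjectures for unitary groups}, Invent. Math. 225 (2021).

\bibitem[BP25]{BP25} R. Beuzart-Plessis, \emph{The Hiraga--Ichino--Ikeda conjecture on formal degrees for classical groups}, preprint, 2025.

\bibitem[CF]{CF} S. Cotner and T. Feng, \emph{Local Langlands functoriality for Yu's supercuspidals II: Fargues--Scholze's parametrization}, arXiv:2609.16387.

\bibitem[DHKM24]{DHKM24} J.-F. Dat, D. Helm, R. Kurinczuk and G. Moss, \emph{Local Langlands in families: the banal case}, arXiv:2406.09283.

\bibitem[DHKM25]{DHKM25} J.-F. Dat, D. Helm, R. Kurinczuk and G. Moss, \emph{Moduli of Langlands parameters}, J. Eur. Math. Soc. 27 (2025).

\bibitem[DvHKZ]{DvHKZ} P. Daniels, P. van Hoften, D. Kim and M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties II}, arXiv:2603.24921.

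\bibitem[FS]{FS} L. Fargues and P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[GI]{GI} W. T. Gan and A. Ichino, \emph{Formal degrees and local theta correspondence}, Invent. Math. 195 (2014).

\bibitem[GK]{GK} J. Girsch and R. Kurinczuk, \emph{Langlands--Shahidi gamma factors and local transfer in families}, arXiv:2610.31615.

\bibitem[GT]{GT} W. T. Gan and S. Takeda, \emph{The local Langlands conjecture for $GSp(4)$}, Ann. of Math. 173 (2011).

\bibitem[Ham]{Ham} L. Hamann, \emph{Compatibility of the Fargues--Scholze and Gan--Takeda local Langlands}, arXiv:2109.01210.

\bibitem[HII]{HII} K. Hiraga, A. Ichino and T. Ikeda, \emph{Formal degrees and adjoint $\gamma$-factors}, J. Amer. Math. Soc. 21 (2008), and Correction, ibid.

\bibitem[HM]{HM} D. Helm and G. Moss, \emph{Converse theorems and the local Langlands correspondence in families}, Invent. Math. 214 (2018).

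\bibitem[HO]{HO} G. Heckman and E. Opdam, \emph{Yang's system of particles and Hecke algebras}, Ann. of Math. 145 (1997).

\bibitem[KO]{KO} D. Kazhdan and A. Okounkov, \emph{On the unramified Eisenstein spectrum}, arXiv preprint, 2022.

\bibitem[Kos]{Kos} B. Kostant, \emph{Lie group representations on polynomial rings}, Amer. J. Math. 85 (1963).

\bibitem[LNY]{LNY} P. Li, D. Nadler and Z. Yun, \emph{Functions on the commuting stack via Langlands duality}, Ann. of Math. 200 (2024).

\bibitem[LS]{LS} T.-J. Li and J. Shotton, \emph{On endomorphism algebras of Gelfand--Graev representations II}, Bull. Lond. Math. Soc. 55 (2023).

\bibitem[Mac]{Mac} I. G. Macdonald, \emph{Spherical functions on a group of $p$-adic type}, Ramanujan Institute, 1971.

\bibitem[Moh]{Moh} S. Mohrdieck, \emph{Conjugacy classes of non-connected semisimple algebraic groups}, Transform. Groups 8 (2003).

\bibitem[MR]{MR} B. Mazur and L. Roberts, \emph{Local Euler characteristics}, Invent. Math. 9 (1970).

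\bibitem[Pen]{Pen} H. Peng, \emph{Fargues--Scholze parameters and torsion vanishing for special orthogonal and unitary groups}, arXiv preprint, 2025.

\bibitem[Sha]{Sha} F. Shahidi, \emph{A proof of Langlands' conjecture on Plancherel measures; complementary series for $p$-adic groups}, Ann. of Math. 132 (1990).

\bibitem[Ste]{Ste} R. Steinberg, \emph{Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc. 80, 1968.

\bibitem[Wal]{Wal} J.-L. Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu 2 (2003).

\bibitem[Wen]{Wen} R. Wendt, \emph{Weyl's character formula for non-connected Lie groups and orbital theory for twisted affine Lie algebras}, J. Funct. Anal. 180 (2001).

\bibitem[Xu]{Xu} B. Xu, \emph{On the cuspidal support of discrete series for $p$-adic quasisplit $Sp(N)$ and $SO(N)$}, Manuscripta Math. 154 (2017).

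\bibitem[Zhu]{Zhu} X. Zhu, \emph{Tame categorical local Langlands correspondence}, arXiv preprint, 2025.

\end{thebibliography}
\end{document}
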